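# Voss's theorem for smooth Weingarten spheres

Claude

*Autonomous unpublished manuscript*

**Abstract.** Voss proved in 1959 that every real analytic Weingarten sphere in $\mathbb R^3$ is a surface of revolution. We remove the analyticity of the surface. Every $C^\infty$ sphere immersed in $\mathbb R^3$, $\mathbb S^3$ or $\mathbb H^3$ whose principal curvatures satisfy a nontrivial real analytic relation is a surface of revolution. The relation may be hyperbolic, singular or of mixed type. The same conclusion holds for smooth relations of finite type and for hyperbolic $C^1$ relations. It fails for $C^k$ surfaces, for every finite $k$, and for general regular $C^1$ relations.

## 1. Introduction

A surface is *Weingarten* if its principal curvatures satisfy a relation $W(\kappa_1,\kappa_2)=0$. The problem of determining the closed Weingarten surfaces of genus zero goes back to Hopf [H1, H2]. The best previous results known to me are these.

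* **Analytic surfaces.** Every real analytic Weingarten sphere in $\mathbb R^3$ is rotational (Voss [V]). Gálvez and Mira [GM2] proved an analogue for analytic solutions of overdetermined problems.
* **Smooth surfaces, elliptic relations.** Such spheres are round. After work of Hartman–Wintner [HW], Chern [C] and Bryant [B], this was proved for all elliptic relations by Gálvez–Mira [GM1]. Gálvez–Mira–Tassi [GMT] need only a uniformly elliptic inequality near the umbilics.
* **Non-analytic surfaces, non-elliptic relations.** Apart from the classical case of a constant principal curvature [ST], classifications have assumed rotational symmetry [LP, GR]. The exception is the recent theorem of Cheng [Ch] on a question of Yau [Y, Problem 58]: closed $C^4$ surfaces with $\kappa_2=c\kappa_1^3$ are ellipsoids of revolution. This is false in class $C^2$ [FM].

We prove Voss's theorem for smooth surfaces, with no assumption on the type of the relation. Let $\bar M$ be $\mathbb R^3$, $\mathbb S^3$ or $\mathbb H^3$, with curvature $\bar K\in\{0,1,-1\}$. A function or tensor is *flat* at a point if it vanishes there to infinite order.

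**Theorem 1.** *Let $X:S^2\to\bar M$ be a $C^\infty$ immersion whose principal curvatures satisfy $W(\kappa_1,\kappa_2)=0$, in some order, at each point. Assume that $W:\mathbb R^2\to\mathbb R$ satisfies one of the following.*

* *(a) $W$ is real analytic and not identically zero.*
* *(b) $W$ is $C^\infty$, and at each zero $(a,b)$ neither $W(\cdot,b)$ nor $W(a,\cdot)$ is flat.*
* *(c) $W$ is $C^1$, and $\partial_1W\,\partial_2W\ne0$ at each zero.*

*Then $X$ is a surface of revolution.*

The proof uses only the shape of the *curvature diagram* $\mathcal D\subset\mathbb R^2$, the set of pairs of principal curvatures taken in both orders.

**Definition.** A closed set $\mathcal D\subset\mathbb R^2$ is *tame* if it has empty interior and each $(a,b)\in\mathcal D$ admits a $\delta\in(0,1)$ with the following property. For every $(a+x,b+y)\in\mathcal D$ near $(a,b)$, the numbers $d_-=\min(|x|,|y|)$ and $d_+=\max(|x|,|y|)$ satisfy both

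$$d_-\ge\delta d_+\quad\text{or}\quad d_-\le d_+^{1+\delta},\tag{G}$$

$$d_-=0\quad\text{or}\quad d_-\ge d_+^{1/\delta}.\tag{L}$$

Let $A$ be the shape operator. At an umbilic $p$ with $A(p)=cI$, put $B=A-cI$. Write the surface near $p$ as a normal graph, of height $h$, over the tangent totally umbilic surface $\Sigma_c$ with shape operator $cI$. Use normal coordinates $z\in\mathbb C$ on $\Sigma_c$. We call $p$

* a *pole* if the leading Taylor term of $h$ is $a|z|^{n+2}$, with $n\ge2$ even;
* *harmonic of order $n\geq1$* if the leading term is $\operatorname{Re}(az^{n+2})$;
* *cuspidal* if $\det B=o(|B|^2)$ at $p$.

Cuspidal umbilics need not be isolated.

**Theorem 2.** *Let $M$ be a closed connected oriented surface of genus $g$. Let $X:M\to\bar M$ be a $C^\infty$ immersion that has a tame diagram and is not totally umbilic.*

1. *At every umbilic, $B$ vanishes to finite order. Every umbilic is a pole, harmonic or cuspidal.*
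2. *There are finitely many poles and harmonic umbilics. If the latter have orders $n_i$, then $\sum n_i-2\,\#\{\text{poles}\}=4g-4$.*
3. *If there is a pole, in particular if $g=0$, then $M$ is a sphere and $X$ is a surface of revolution.*

Theorem 2 contains Theorem 1 and Voss's theorem (§2.1). It also gives a result in every genus.

**Corollary 3.** *Let $W$ be $C^1$, with $\partial_1W\,\partial_2W<0$ on its zero set. A closed connected oriented $C^\infty$ surface satisfying $W=0$ is a sphere of revolution or a torus without umbilics.*

Some hypothesis on both the surface and the relation is necessary.

**Proposition 4.** *There are non-rotational convex spheres in $\mathbb R^3$ of each of the following kinds:*

* *of class $C^k$, for any given finite $k\geq2$, and satisfying a nontrivial polynomial relation;*
* *of class $C^\infty$, and satisfying a $C^1$ relation with $dW\neq0$.*

Theorem 1 does not cover smooth non-analytic $W$ that are flat along a horizontal or vertical line at some zero. I make no claim about these when the diagram is not tame.

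**Method.** The starting point is the idea of [Ch]. One subtracts the tangent sphere, identifies the leading Taylor term, and uses an energy estimate for the angular derivative to turn a radial leading term into exact symmetry. The symmetry is then propagated across whole circles. We apply this to the universal equation $d\operatorname{tr}A\wedge d\det A=0$, which is treated by power series in [V, GM2].

General relations create three new difficulties. Umbilics of infinite order must be excluded where the equation degenerates (§3). Non-isolated umbilics must be removed from the index count (§4). Symmetry must be carried across characteristic circles and changes of type (§§5–6).

## 2. Preliminaries

### 2.1. Tame relations

**Lemma 2.1.** *In each case of Theorem 1, the set $W^{-1}(0)$ is tame.*

*Proof.* The interior is clearly empty. Translate a given zero to the origin. In case (c), $|x|$ and $|y|$ are comparable on the zero set, which gives (G) and (L).

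In cases (a) and (b), let $W_d$ be the leading Taylor term of $W$, of degree $d$. At a zero with $|y|\le|x|$ and $x\ne0$, the ratio $\xi=y/x$ satisfies $|W_d(1,\xi)|\le C|x|$. Also $|\xi|^d\le C|W_d(1,\xi)|$ for small $\xi$. So either $\xi$ is bounded away from $0$, or $|\xi|\le C|x|^{1/d}$. The case $|x|\le|y|$ is symmetric, and (G) follows.

In case (b), let $W(x,0)$ have order $n$. On the zero set, $|x|^n\le C|W(x,0)|\le C'|y|$. A similar bound holds with $x$ and $y$ exchanged, and this gives (L). In case (a), write $W=x^iy^jW_0$ with $W_0$ divisible by neither $x$ nor $y$, and apply the same argument to $W_0$. ∎

Tameness passes to closed subsets and finite unions. Hence Theorem 2 implies Theorem 1.

The diagram of a closed analytic Weingarten surface is subanalytic of dimension at most one, hence semianalytic [BM, Theorem 6.1]. It therefore lies locally in the zero set of a nonzero analytic function, and is tame. So Theorem 2 also implies Voss's theorem.

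### 2.2. Quoted results

**(Q1)** [AIM, Chapters 3 and 5]. A nonconstant $C^1$ map $G$ from a plane disc to the plane with $\|DG\|^2\le C\det DG$ has the form $f\circ\chi$. Here $f$ is holomorphic and $\chi$ is a homeomorphism with locally Hölder inverse. In particular, $G$ is constant on no open set, and $G-G(p)$ does not vanish to infinite order at any point $p$.

**(Q2)** ([H1]; see [Ch, Lemma 2.2]). Let $P\ne0$ be a real homogeneous polynomial on $\mathbb R^2$ of degree $n+2\ge3$. Suppose $(1+\sigma)^2\det D^2P=\sigma(\Delta P)^2$ for a real $\sigma\ne0,-1$. Then $n$ is even and $P=a|z|^{n+2}$.

**(Q3)** [HN]. A smooth entire graph of zero Gauss curvature is a cylinder. Thus if $P$ is a polynomial on $\mathbb R^2$ with $\det D^2P\equiv0$, then $D^2P$ has a constant nonzero null vector.

### 2.3. The equation for the angular derivative

Until §7, $X$ is as in Theorem 2. We use the standard linear models of $\bar M$, so the unit normal satisfies $d\mathbf n=-dX\circ A$. Since $\mathcal D$ has empty interior,

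$$d\operatorname{tr}A\wedge d\det A=0.\tag{1}$$

Let $\Sigma$ be a surface with shape operator $A_0$. The shape operator of a normal graph over $\Sigma$ is a smooth function of the 2-jet $j^2h$ of its height. Its linearization at $h=0$ is

$$w\mapsto\operatorname{Hess}w+(A_0^2+\bar KI)w.\tag{2}$$

Suppose $\Sigma$ is rotational, with meridian arclength $s$ and angle $\theta$. Put $w=h_\theta$, and let $\dot A$ be the linearization at $h$ applied to $w$. Its coefficients differ from those of (2) by smooth terms of size $O(|j^2h|)$.

Rotational invariance gives $(\operatorname{tr}A)_\theta=\operatorname{tr}\dot A$ and $(\det A)_\theta=\operatorname{tr}(\operatorname{adj}A\cdot\dot A)$. So (1) becomes a linear second order equation for $w$:

$$\operatorname{tr}(\mathcal M\dot A)=0,\qquad \mathcal M=(\operatorname{tr}A)_s\operatorname{adj}A-(\det A)_sI.\tag{3}$$

The matrix $\mathcal M$ is unchanged when $A$ is replaced by $A-cI$.

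### 2.4. Extrapolation

Write $D(q,R)$ for a geodesic disc in $M$.

**Lemma 2.2.** *Let $F$ be a smooth tensor field on $M$ and let $N\ge2$. There is a constant $C$ such that for all $q\in M$, all small $0<\varrho\le R$, and $j=0,1,2$,*

$$\sup_{D(q,R)}|\nabla^jF|\le CR^{-j}(R/\varrho)^N\Big(\sup_{D(q,\varrho)}|F|+R^{N+1}\Big).$$

*Proof.* Take the Taylor polynomial of $F$ of degree $N$ in normal coordinates at $q$. By equivalence of norms on polynomials, its coefficients of degree $i$ are at most $C\varrho^{-i}(\sup_{D(q,\varrho)}|F|+\varrho^{N+1})$. The $j$-th derivatives of the remainder are $O(R^{N+1-j})$ on $D(q,R)$. ∎

## 3. Umbilics have finite order

Fix $(c,c)\in\mathcal D$ and a corresponding $\delta$. Let $\alpha,\beta$ be the eigenvalues of $B=A-cI$, with $|\beta|\le|\alpha|=|B|$. By (G), for small $\varepsilon_0$ the set $\{0<|B|<\varepsilon_0\}\subset M$ is the disjoint union of its three subsets

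$$\Omega_\pm=\{\pm\det B\ge\delta|B|^2\},\qquad \Omega_0=\{|\det B|\le|B|^{2+\delta}\}.$$

Each is relatively closed, so each is open. We may assume $|\beta|\le|\alpha|/2$ on $\Omega_0$. A zero of $B$ is cuspidal exactly when it has a neighbourhood disjoint from $\Omega_+\cup\Omega_-$.

The next lemma adapts the quasiregularity arguments of [GMT, Ch].

**Lemma 3.1.** *If a zero $p$ of $B$ is not cuspidal, then $B$ is not flat at $p$, and $|\det B|\ge\delta|B|^2$ near $p$.*

*Proof.* Let $\pi$ be the orthogonal projection onto $dX(T_pM)$. Use $\pi\circ X$ as a coordinate on a small disc $U$ about $p$. The map $G=-\pi(\mathbf n+cX)$ satisfies $dG=d(\pi X)\circ B$. Hence $\det DG=\det B$, and $\|DG\|$ is comparable to $|B|$.

Let $\Omega$ be one of the sets $\Omega_\pm$ that meets $U$. We claim that the continuous form $1_\Omega\,dG$ is closed. Take a smooth $\chi$ with $\chi=0$ on $[0,1]$ and $\chi=1$ on $[2,\infty)$. The forms $\chi(|dG|/\varepsilon)1_\Omega\,dG$ are smooth and converge uniformly to $1_\Omega\,dG$ as $\varepsilon\to0$. Their exterior derivatives are uniformly bounded and vanish outside $\{\varepsilon<|dG|<2\varepsilon\}$, whose area tends to zero. This proves the claim.

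So $1_\Omega\,dG=d\tilde G$ for a nonconstant $C^1$ map $\tilde G$. After a reflection if necessary, (Q1) applies to $\tilde G$. Therefore $\Omega$ is dense in $U$ and $B$ is not flat at $p$. ∎

At a cuspidal point we use a global argument. It is a quantitative form of a classical fact about developable surfaces [HN, M]: along a ruling, the reciprocal of the nonzero principal curvature is an affine function.

**Proposition 3.2.** *$B$ is not flat at any point of $M$.*

*Proof.* The set of flat points is closed, and $B\not\equiv0$. So it suffices to show that $B$ vanishes near each flat point $p$. Suppose it does not. By Lemma 3.1, $p$ is cuspidal.

**Step 1: structure equations.** On $\Omega_0$ let $e_1,e_2$ be local unit eigenvectors for $\alpha,\beta$. Define $m$ and $k$ by $\nabla_{e_1}e_2=me_1$ and $\nabla_{e_2}e_1=ke_2$. The Codazzi and Gauss equations are

$$e_2\alpha=-m(\alpha-\beta),\qquad e_1\beta=k(\alpha-\beta),\qquad e_2m+m^2+e_1k+k^2=-K_M,\tag{4}$$

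where $K_M=\bar K+(c+\alpha)(c+\beta)$. Since $|\alpha-\beta|\ge|\alpha|/2$,

$$|m|+|k|+\frac{|\nabla\alpha|}{|\alpha|}\le C\frac{|\nabla B|}{|\alpha|},\qquad \frac{|\nabla^2\alpha|}{|\alpha|}\le C\Big(\frac{|\nabla^2B|}{|\alpha|}+\frac{|\nabla B|^2}{\alpha^2}\Big).\tag{5}$$

**Step 2: choice of a point.** Fix an integer $N\ge30/\delta$ and put $\eta=\delta/(20N+50)$. By flatness, $|B|^{\eta/2}\le\varrho/4$ on $\overline{D(p,\varrho)}$ for all small $\varrho$. Pick $q_0\in D(p,\varrho/4)$ with $B(q_0)\ne0$. Let $q$ maximize $|B|^{\eta/2}-\operatorname{dist}(\cdot,q_0)$ on $\overline{D(p,\varrho)}$.

The maximum is positive, so $t:=|B(q)|>0$ and $q\in D(p,\varrho/2)$. Maximality gives $|B|\le2^{2/\eta}t$ on $D(q,t^{\eta/2})$.

We let $\varrho\to0$, so that $t\to0$. All constants below are independent of $t$. Put

$$R=t^{\delta/10},\quad\Lambda=t^{-\eta},\qquad\text{so that}\qquad t^\delta=R^{10},\quad\Lambda^{2N+5}=R^{-1},\quad R^N\le t^3.$$

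Apply Lemma 2.2 with both radii equal to $t^{\eta/2}$ and with degree at least $2/\eta$. It gives $|\nabla B|\le C\Lambda^{1/2}t$ on $D(q,t^{\eta/2})$. Since $R\Lambda^{1/2}\to0$, the disc $D(q,3R)$ lies in $\Omega_0$, and on it

$$|\alpha|=t(1+o(1)),\qquad |m|+|k|\le C\Lambda^{1/2}.\tag{6}$$

**Step 3: a strip of curvature lines.** Let $u\mapsto\Phi(u,0)$, for $|u|\le R$, be the $e_1$-curve with $\Phi(0,0)=q$. Let $s\mapsto\Phi(u,s)$ be the $e_2$-curves issuing from it, with the frame chosen continuously along $\Phi$. Write $\Phi_u=Je_1+J_1e_2$. From $\nabla_s\Phi_u=\nabla_u\Phi_s$ and (4) we get

$$J_s=mJ,\quad (J_1)_s=-kJ,\quad J_{ss}=-(K_M+e_1k+k^2)J,\quad(\log|\alpha J|)_s=m\beta/\alpha,\tag{7}$$

with $J=1$ and $J_1=0$ at $s=0$.

Put $\lambda=\bar K+c^2$. If $\lambda>0$, let $L=2\pi/\sqrt\lambda$. If $\lambda\le0$, plane curves of constant curvature $c$ in $\bar M$ are unbounded. In that case choose $L$ so that the endpoints of such an arc of length $L$ are farther apart than $\operatorname{diam}X(M)$.

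Let $S\le L$ be the largest number such that $\Phi$ is defined on $\mathcal R=[-R,R]\times[-S,S]$, takes values in $\Omega_0$, and satisfies

$$\Lambda^{-1}\le J\le\Lambda,\qquad|J_1|\le1,\qquad t/2\le|\alpha|J\le2t.\tag{8}$$

By (6) and (7), $S\ge R$. The bounds (8) give $t/(2\Lambda)\le|\alpha|\le2\Lambda t$, which confines $\Phi$ to a compact subset of $\Omega_0$. So the largest $S$ exists, and $\Phi$ extends slightly beyond it.

**Step 4: estimates on the strip.** By (8), $\|D\Phi\|$ and $\|D\Phi^{-1}\|$ are at most $2\Lambda$. Each $\zeta\in\mathcal R$ lies within $R/(4\Lambda)$ of the centre $\zeta'$ of a disc of radius $R/(8\Lambda)$ contained in $\mathcal R$. Thus $\operatorname{dist}(\Phi(\zeta),\Phi(\zeta'))\le R/2$. By path lifting, $\Phi(\mathcal R)$ contains $D(\Phi(\zeta'),R/(16\Lambda^2))$.

On $\Phi(\mathcal R)$ we have $|B|\le2\Lambda t$ and $|\det B|\le(2\Lambda t)^{2+\delta}$. Apply Lemma 2.2 at $\Phi(\zeta')$ to the smooth fields $B$ and $\det B$. On $D(\Phi(\zeta),R/2)$ we obtain, for $j\le2$,

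$$|\nabla^jB|\le CR^{-j}\Lambda^{2N+1}t,\qquad|\nabla^j\det B|\le CR^{-j}\Lambda^{2N+3}t^{2+\delta}.\tag{9}$$

At $\Phi(\zeta)$ we have $|\alpha|\ge t/(2\Lambda)$. So (5) and (9) give

$$|m|\le CR^{-2},\qquad|\nabla^j\alpha|\le CR^{-2j}|\alpha|,\qquad|\nabla^j\det B|\le CR^{9-j}\alpha^2.$$

Since $\beta=\det B/\alpha$, it follows that $|\nabla^j\beta|\le CR^{9-2j}|\alpha|$. Using $k=e_1\beta/(\alpha-\beta)$, we conclude that on $\mathcal R$

$$|k|+|e_1k|+|m\beta/\alpha|\le CR^5,\qquad J_{ss}+(\lambda+O(R^5))J=0.\tag{10}$$

Thus $(J^2+J_s^2)^{1/2}$ varies by a bounded factor along each $e_2$-curve. At $s=0$ it lies in $[1,C\Lambda^{1/2}]$. With (7), this yields

$$J\le C\Lambda^{1/2},\qquad J_1=o(1),\qquad|\alpha|J=t(1+o(1)).\tag{11}$$

All the inequalities in (8) are therefore strict, except possibly $J\ge\Lambda^{-1}$.

**Step 5: the strip focuses.** Suppose $S=L$. If $\lambda>0$, then (10) and Sturm comparison give a zero of $J$, contrary to (8). If $\lambda\le0$, consider the equations along an $e_2$-curve:

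$$X_s=e_2,\qquad(e_2)_s=(c+\beta)\mathbf n-\bar KX-ke_1,\qquad\mathbf n_s=-(c+\beta)e_2.\tag{12}$$

Since $k,\beta=o(1)$, the curve is within $o(1)$ of a plane curve of curvature $c$. This contradicts the choice of $L$.

So $S<L$. After reversing $s$ if necessary, there is a $u_0$ with $J(u_0,S)=\Lambda^{-1}$.

**Step 6: focusing contradicts smoothness.** Work on the curve $u=u_0$ and put $v=-J_s(S)\geq0$. By Step 4, $v\ge1/C$, and $|J_s|\le Cv$ along the curve.

Put $\ell=1/(\Lambda v)\le Ct^\eta$. Since $J(0)=1$, we have $S\ge1/(Cv)>\ell$. On $[S-\ell,S]$ we have $J\le C/\Lambda$, hence $|J_{ss}|\le C/\Lambda$. Therefore $J(S-\ell x)=\Lambda^{-1}(1+x+o(1))$, uniformly for $x\in[0,1]$. By (11),

$$\frac{\operatorname{tr}B(\Phi(u_0,S-\ell x))}{\Lambda t}=\pm\frac1{1+x}+o(1).\tag{13}$$

This arc has geodesic curvature $O(R^5)$. So it stays within $O(R^5)$ of the geodesic $\gamma$ that has the same position and velocity at $s=S$. By (9), $|\nabla B|\le CR^{-2}t$ within distance $R/2$ of the arc. Hence (13) also holds for $f(s)=\operatorname{tr}B(\gamma(s))$.

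Each derivative of $f$ is bounded independently of $t$. Fix an integer $N'\ge1/\eta$. By Taylor's theorem, $f(S-\ell x)$ differs from a polynomial in $x$ of degree at most $N'$ by $O(\ell^{N'+1})=o(\Lambda t)$. So $1/(1+x)$ is a uniform limit on $[0,1]$ of polynomials of degree at most $N'$. This is impossible. ∎

## 4. Counting umbilics

**Proof of Theorem 2(1).** Finite order is Proposition 3.2. Let $p$ be a non-cuspidal umbilic. By (2),

$$B=\operatorname{Hess}h+(c^2+\bar K)hI+O(|j^2h|^2).$$

So $h$ has a leading Taylor term $P$ of some degree $n+2\ge3$, and $B=D^2P+O(|z|^{n+1})$.

Put $T=\Delta P$ and $E=\det D^2P$. Lemma 3.1 gives $|E|\ge\delta|D^2P|^2$. The leading part of (1) is $dT\wedge dE=0$. Contracting with the Euler vector field gives $T\,dE=2E\,dT$.

If $T\equiv0$, then $p$ is harmonic. Otherwise $E/T^2$ is a nonzero constant. It equals $\sigma/(1+\sigma)^2$, where $\sigma\ne0,-1$ is the ratio of the eigenvalues of $D^2P$ at a point with $T\ne0$. By (Q2), $p$ is a pole. ∎

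**Proof of Theorem 2(2).** The Hopf differential $Q$ is the $(2,0)$-part of the second fundamental form. It is a section of a complex line bundle of degree $4g-4$, and its zeros are the umbilics.

At a non-cuspidal umbilic, $Q=(P_{zz}+O(|z|^{n+1}))\,dz^2$. So the zero is isolated. Its index is $n$ at a harmonic umbilic and $-2$ at a pole.

Every umbilic near a cuspidal umbilic is cuspidal with the same value $c$, because $\Omega_0$ contains no umbilics. By compactness there are finitely many non-cuspidal umbilics, and the cuspidal ones form finitely many disjoint compact sets $Z_c$. It therefore suffices to modify $Q^2$ in a small neighbourhood of each $Z_c$ so that it has no zeros there.

For $q\in M$, pull back the bilinear form $\langle B\,\cdot,B\,\cdot\rangle$ by $\exp_q$. Let $T_\varrho(q)$ be its average over the disc of radius $\varrho$ in $T_qM$. This is a symmetric bilinear form on $T_qM$, continuous in $q$.

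*Claim. There is a neighbourhood $V$ of $Z_c$ on which $T_\varrho$ has distinct eigenvalues for all small $\varrho>0$.*

Suppose the claim fails along sequences $q_i\to p\in Z_c$ and $\varrho_i\to0$. Let $b_i(x)$ be the matrix of $\exp_{q_i}^*\langle B\,\cdot,\cdot\rangle$ at $\varrho_ix$, in an orthonormal basis of $T_{q_i}M$. Let $n$ be the order of $B$ at $p$.

Some $n$-th derivative of $B$ is bounded away from zero near $p$. So the Taylor polynomial of $b_i$ of degree $n$ has norm $t_i\ge\varrho_i^n/C$, and $t_i\to0$. The remainder is $O(\varrho_i^{n+1})$ in $C^1_{\rm loc}$. Hence a subsequence of $b_i/t_i$ converges in $C^1_{\rm loc}$ to a nonzero symmetric polynomial matrix $b$.

The Codazzi equation passes to the limit, so $b$ is the Hessian of a polynomial. The inequality $|\det B|\le|B|^{2+\delta}$ gives $\det b\equiv0$. By (Q3), $b$ has a constant null vector. Thus $T_{\varrho_i}(q_i)/t_i^2$ converges to the average of $b^2$ over the unit disc, which has rank one. This contradiction proves the claim.

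Take $V\subset Z_c\cup\Omega_0$. Let $Q_\varrho$ be the $(2,0)$-part of $T_\varrho$; it has no zeros in $V$. Since $B^2=(\operatorname{tr}B)B-(\det B)I$, we have $Q_\varrho\to(\operatorname{tr}B)Q$ uniformly as $\varrho\to0$.

Choose a cutoff $0\le\chi\le1$, compactly supported in $V$ and equal to $1$ near $Z_c$. The closure of $\{0<\chi<1\}$ is a compact subset of $\Omega_0$. On it,

$$\chi Q_\varrho^2+(1-\chi)Q^2\longrightarrow\big(\chi(\operatorname{tr}B)^2+1-\chi\big)Q^2\ne0$$

uniformly. So for small $\varrho$ the left side has no zeros in $V$. Counting the zeros of the modified section gives $2\sum n_i-4\,\#\{\text{poles}\}=8g-8$. ∎

## 5. A uniqueness lemma

In this section and the next, $O(s^j)$ denotes $s^j$ times a function that is smooth on $[0,\varepsilon)\times S^1$. Put $\partial=s\,\partial_s$.

**Lemma 5.1.** *Let $w$ be smooth on $[0,\varepsilon)\times S^1$ and flat along $s=0$. Suppose*

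$$\partial^2w+2d\,\partial w_\theta+aw_{\theta\theta}+b\,\partial w+ew_\theta+qw=0.$$

*Assume that, for an integer $j\ge0$ and real constants $a_0\ne0$, $b_0$, $q_0$,*

$$a=a_0s^j+O(s^{j+1}),\qquad d,e=O(s^{j+1}),\qquad b=b_0+O(s),\qquad q=q_0+O(s).$$

*Then $w=0$ near $s=0$.*

*Proof.* Replace $\theta$ by the solution $\vartheta=\theta+O(s^{j+1})$ of $\vartheta_s+(d/s)\vartheta_\theta=0$. In the new coordinates the vector field $\partial+d\,\partial_\theta$ becomes $\partial$, and the equation has the same form with $d=0$. We keep the name $\theta$.

Put $\tau=\log s$, $v=s^{b_0/2}w$ and $\gamma=q_0-b_0^2/4$. Then

$$Pv:=v_{\tau\tau}+(av_\theta)_\theta+\gamma v\quad\text{satisfies}\quad|Pv|\le Cs\big(|v|+|v_\tau|+|a|^{1/2}|v_\theta|\big).\tag{14}$$

Also $a_\tau=(j+O(s))a$. As $\tau\to-\infty$, the function $v$ and its derivatives decay faster than every exponential.

*Case $a_0<0$.* The energy $\mathcal E=\int(v_\tau^2+|a|v_\theta^2+v^2)\,d\theta$ satisfies $\mathcal E'\le C\mathcal E$ for $\tau$ near $-\infty$. Hence $\mathcal E(\tau)\le e^{C(\tau-\tau')}\mathcal E(\tau')$, and the right side tends to $0$ as $\tau'\to-\infty$.

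*Case $a_0>0$.* We prove a Carleman estimate with the weight $\varphi=-\tau+e^{\tau/2}$. For $\tau\le0$ we have $-1\le\varphi'\le-\frac12$, $\varphi''=\sqrt s/4$ and $\varphi''''=\sqrt s/16$.

Let $f$ decay like $v$ and be supported in $\tau<\tau_0<0$. For $\omega\ge1$ put $z=e^{\omega\varphi}f$. Then $e^{\omega\varphi}Pf=P_1z+P_2z$, where

$$P_1z=z_{\tau\tau}+(az_\theta)_\theta+(\gamma+\omega^2\varphi'^2)z,\qquad P_2z=-\omega(2\varphi'z_\tau+\varphi''z).$$

Integration by parts in $L^2(d\tau\,d\theta)$ gives

$$2\langle P_1z,P_2z\rangle=\iint\Big(4\omega\varphi''z_\tau^2+(4\omega^3\varphi'^2\varphi''-\omega\varphi'''')z^2-2\omega\varphi'a_\tau z_\theta^2\Big).$$

Set

$$\mathcal N=\|P_1z\|^2+\iint\sqrt s\,(\omega z_\tau^2+\omega^3z^2),\qquad\mathcal A=\omega\iint\sqrt s\,az_\theta^2.$$

Since $j\ge0$, we have $a_\tau\ge-Csa$. Therefore $\|e^{\omega\varphi}Pf\|^2\ge\mathcal N/8-Ce^{\tau_0/2}\mathcal A$. Pairing $P_1z$ with $-\omega\sqrt s\,z$ gives $\mathcal A\le C\mathcal N$. These constants are independent of $\omega$ and of $\tau_0$ near $-\infty$. Fixing $\tau_0$ sufficiently negative, we obtain

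$$\omega\iint\sqrt s\,e^{2\omega\varphi}\big(\omega^2f^2+f_\tau^2+af_\theta^2\big)\le C\|e^{\omega\varphi}Pf\|^2.$$

Apply this to $f=\chi(\tau)v$, where $\chi=1$ for $\tau\le\tau_0-1$. For large $\omega$, (14) shows that the part of the right side over $\tau\le\tau_0-1$ is absorbed by the left side. The remaining part is at most $Ce^{2\omega\varphi(\tau_0-1)}$. Since $\varphi$ is strictly decreasing, letting $\omega\to\infty$ gives $v=0$ for $\tau<\tau_0-1$. ∎

## 6. Rotational symmetry

### 6.1. Near a pole

**Lemma 6.1.** *Near a pole $p$, the surface is invariant under the rotations about the normal geodesic at $p$.*

*Proof.* Use geodesic polar coordinates $(s,\theta)$ on $\Sigma_c$. In the polar orthonormal frame, $B=bs^n(\operatorname{diag}(n+1,1)+O(s))$ for a constant $b\ne0$. Hence

$$\mathcal M=-n^2b^2s^{2n-1}\big(\operatorname{diag}(1,-n-1)+O(s)\big).$$

Up to terms with $O(s)$ coefficients, the matrix $s^2\dot A$ has diagonal entries $\partial^2w-\partial w$ and $w_{\theta\theta}+\partial w$, and off-diagonal entries $\partial w_\theta-w_\theta$. So (3) becomes

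$$\partial^2w-(n+2)\partial w-(n+1)w_{\theta\theta}=\mathcal Fw,$$

where $\mathcal F$ is a second order operator in $\partial,\partial_\theta$ with $O(s)$ coefficients.

The leading term of $h$ is radial, so $w=h_\theta=O(s^{n+3})$. Suppose $w$ has a leading term $s^\ell f(\theta)$, with $\ell\ge n+3$. Then $(n+1)f''=\ell(\ell-n-2)f$, which has no nonzero periodic solution. So $w$ is flat along $s=0$. Lemma 5.1 with $j=0$ gives $w=0$ near $p$. ∎

### 6.2. Across a parallel

Let $\mathsf R_\theta$ denote the rotations of Lemma 6.1. Put $F(s,\theta)=\exp_p(se^{i\theta})$, $Y=X\circ F$ and $r=|Y_\theta|$. Let $S\in(0,\infty]$ be the largest number such that

$$Y(s,\theta)=\mathsf R_\theta Y(s,0)\quad\text{and}\quad r(s)>0\qquad\text{for }0<s<S.$$

By the Gauss lemma, $Y$ is on this range a surface of revolution with metric $ds^2+r^2d\theta^2$. Its meridian curvature $\mu$ and parallel curvature $\nu$ satisfy

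$$\nu'=(\mu-\nu)\frac{r'}r,\qquad\mu\nu+\bar K=-\frac{r''}r,\qquad\nu^2+\bar K=\frac{1-r'^2}{r^2}.\tag{15}$$

These are the Codazzi equation, the Gauss equation, and the formula for the curvature of a parallel circle. In particular, where $r>0$,

$$r'=r''=0\quad\Longrightarrow\quad\nu(\nu-\mu)=r^{-2}\ne0.\tag{16}$$

**Proposition 6.2.** *If $S<\infty$, then $r(S)=0$.*

*Proof.* Suppose $r(S)>0$. Then $F$ is a local diffeomorphism near the circle $s=S$. We show that the symmetry extends past this circle, which contradicts the maximality of $S$.

**Step 1: $r'$ is not flat at any point of $(0,S]$.** Otherwise let $s_1$ be the first such point. It exists because $r'(0)=1$. Put $x=\mu-\mu(s_1)$ and $y=\nu-\nu(s_1)$.

By (15) and (16), near $s_1$ we have $r'=\psi y'$, where $\psi=r/(\mu-\nu)$ is smooth and nonzero. Also $\nu x+\mu(s_1)y=-r''/r$. Hence

$$x=p_2y''+p_1y'+p_0y\tag{17}$$

with smooth coefficients and $p_2\ne0$. The function $y$ is flat at $s_1$, but at no point of a short interval $I_1=(s_1-\varepsilon,s_1)$.

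By (G), each point of $I_1$ with $(x,y)\ne(0,0)$ satisfies exactly one of the closed conditions

$$\text{(I)}\ \ |y|\ge\delta|x|,\qquad\qquad\text{(II)}\ \ |y|\le|x|^{1+\delta}.$$

The common zeros of $x$ and $y$ in $I_1$ are isolated. By (17), $y$ cannot have order $2$ at such a zero. If it has order $1$, then (I) holds on both sides. If it has order at least $3$, then $y/x\to0$ and (II) holds on both sides. So one of the two conditions holds throughout $I_1$.

Under (I), we have $|y''|\le C(|y|+|y'|)$. So $y\equiv0$ by Gronwall's inequality, a contradiction.

Under (II), extend $y$ by zero to the right of $s_1$, and let $y_*>0$ be the supremum of $|y|$ on $[\sigma,\infty)$, for $\sigma\in I_1$. The Landau–Kolmogorov inequality on this half-line gives $|x|\le C_Ny_*^{1-2/N}$ on $[\sigma,s_1]$, for every $N>2$. Hence $y_*\le C_N'y_*^{(1-2/N)(1+\delta)}$. For large $N$ this fails as $\sigma\to s_1$, since $y_*\to0$.

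**Step 2: reduction to two cases.** The function $\mu-\nu$ is not flat at $S$. Otherwise $\nu'$ would also be flat by (15). Then $A-\nu(S)I$ would be flat along the circle, contrary to Proposition 3.2. By Step 1 and (15), $\nu'$ is not flat at $S$ either.

Translate $s$ so that the circle is $s=0$. We distinguish two cases according to whether $\mu'$ is flat there.

**Step 3: the case where $\mu'$ is not flat.** Extend the profile curve smoothly past $s=0$ in any way, and let $\Sigma$ be the resulting rotational annulus. Let $r,\mu,\nu$ now refer to $\Sigma$. Near the circle, our immersed annulus is a normal graph over $\Sigma$ whose height $h$ vanishes for $s\le0$. So $h$ and $w=h_\theta$ are flat along $s=0$.

Up to flat terms, $\mathcal M=(\mu-\nu)\operatorname{diag}(-\nu',\mu')$. Divide (3) by $-(\mu-\nu)\nu'$, which has finite order. Using (2), we get

$$w_{ss}+(\mu^2+\bar K)w-\frac{\mu'}{\nu'}\Big(\frac{w_{\theta\theta}}{r^2}+\frac{r'}rw_s+(\nu^2+\bar K)w\Big)=\mathcal Fw,\tag{18}$$

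where $\mathcal F$ is a second order operator with flat coefficients. By (15),

$$\frac{\mu'}{\nu'}\,\frac{r'}r=\frac{r'}r+\frac{(\mu-\nu)'}{\mu-\nu}=O(s^{-1}).$$

Moreover $\mu'/\nu'=O(s^{-2})$. If $r'$ has order at most $1$, this follows from the last identity. If $r'$ has order $i\ge2$, then (15) and (16) show that $\nu'$ has order $i$. In that case $\nu\ne0$, and $\nu\mu'=-(r''/r)'-\mu\nu'$ has order $i-2$.

Multiply (18) by $s^2$ and normalize the coefficient of $\partial^2w$. The result has the form required in Lemma 5.1, with $d$ and $e$ flat. Up to a flat term, $a=-s^2\mu'/(r^2\nu')$, which has a finite order $j\ge0$.

So $w=0$ near the circle, and the annulus is rotational. Its meridians are geodesics that continue the geodesics $F(\cdot,\theta)$. Thus the symmetry of $Y$ extends.

**Step 4: the case where $\mu'$ is flat.** We have $(\mu-\nu)'=\mu'-(\mu-\nu)r'/r$, and $\mu-\nu$ has finite order. Comparing orders gives $\mu(0)\ne\nu(0)$.

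So near the circle the surface has smooth principal curvatures $\kappa_1,\kappa_2$. The function $\kappa_1-\mu(0)$ is flat along the circle, while $|\kappa_2-\nu(0)|$ is comparable to a positive power of $|s|$. Condition (L) forces $\kappa_1\equiv\mu(0)$ near the circle.

By the Codazzi equation, the curvature lines of $\kappa_1$ are then geodesics. Hence they are the curves $F(\cdot,\theta)$. Along them,

$$Y_{ss}=\mu(0)\mathbf n-\bar KY,\qquad\mathbf n_s=-\mu(0)Y_s.$$

The initial data at $s=0$ are equivariant under $\mathsf R_\theta$, so the solutions are too. Again the symmetry extends. ∎

### 6.3. Proof of Theorem 2(3)

Suppose $S=\infty$. Then $\exp_p$ is a local diffeomorphism, hence a covering of the compact surface $M$ by the plane. So $p=F(s,\theta)$ for some $s>0$. The whole parallel through that point consists of umbilics. This is impossible, because a pole is an isolated umbilic.

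So $S<\infty$, and $r(S)=0$ by Proposition 6.2. Thus $F(S,\cdot)$ is a single point $p'$. Put $v(\theta)=-F_s(S,\theta)\in T_{p'}M$.

The function $r$ is a nonzero solution of the Jacobi equation, so $|v'(\theta)|=|r'(S)|\ne0$. The vectors $dX(v(\theta))$ form a nontrivial orbit of the rotations, so $v$ is injective on $\mathbb R/2\pi\mathbb Z$. Hence $v$ is a constant speed diffeomorphism onto the unit circle of $T_{p'}M$.

Now $F(s,\theta)=\exp_{p'}((S-s)v(\theta))$. So $F$ induces a local diffeomorphism onto $M$ from the sphere obtained by collapsing the two boundary circles of $[0,S]\times S^1$. This map is a covering, and it has one sheet because $M$ is orientable. Thus $M$ is a sphere and $X$ is a surface of revolution.

Finally, if $g=0$, a pole exists by part (2). This completes the proofs of Theorems 1 and 2. ∎

## 7. The corollary and the examples

**Proof of Corollary 3.** We may assume the surface is not totally umbilic. Near each umbilic, the relation gives $\det B\ge\delta|B|^2$ for some $\delta>0$. This excludes harmonic and cuspidal umbilics. By Theorem 2(2), the number of umbilics is $2-2g$. So either $g=1$ and there are no umbilics, or $g=0$ and Theorem 2(3) applies. ∎

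**Proof of Proposition 4.** We use rotational bumps with different axes, as in [GM2, §2]. Let $\phi(\sigma)$ equal $\sigma^k$ or $e^{-1/\sigma}$ for $\sigma>0$, and $0$ otherwise.

Write a cap of the unit sphere as a radial graph $z(\rho)$. Modify it on $\rho\le\frac12$ by prescribing

$$z'=\frac{\rho\nu}{\sqrt{1-\rho^2\nu^2}},\qquad\nu=1+\varepsilon\phi(\sigma),\qquad\sigma=\tfrac14-\rho^2.$$

The principal curvatures are $\nu$ and $\mu=(\rho\nu)_\rho=\nu-2\varepsilon(\frac14-\sigma)\phi'(\sigma)$.

Make this modification on two caps with perpendicular axes. The caps are disjoint, and the surface is strictly convex for small $\varepsilon>0$. The two caps are the components of the closure of the non-umbilic set. A circle of rotations preserving the surface would therefore preserve both boundary circles, which is impossible. All curvature pairs lie on the arc $\sigma\mapsto(\nu,\mu)$, $0\le\sigma\le\frac14$.

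If $\phi=\sigma^k$, the surface is $C^k$. The arc has a polynomial parametrization, so it lies on an algebraic curve.

If $\phi=e^{-1/\sigma}$, the surface is $C^\infty$. Along the arc,

$$\frac{d\mu}{d\nu}=3-2\big(\tfrac14-\sigma\big)\frac{\phi''}{\phi'}\le3,$$

and this slope tends to $-\infty$ as $\sigma\to0$. Hence $\nu=f(4\nu-\mu)$ on the arc, for some $f\in C^1(\mathbb R)$. The function $W=\nu-f(4\nu-\mu)$ is $C^1$, and $dW\ne0$ everywhere. ∎
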